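\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\OPT}{\textsc{Opt}\xspace}
\newcommand{\ALG}{\textsc{Alg}\xspace}
\newcommand{\GRID}{\textsc{Grid}\xspace}
\newcommand{\RAISE}{\textsc{Raise}\xspace}
\newcommand{\E}{\mathbf{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\gap}{gap}

\title{Logarithmic Bounds for Exact Online Partitioning\\ into Many Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online balanced partitioning, $n=k\ell$ elements must be kept in $\ell$ clusters of exactly $k$ elements each. An algorithm pays one unit for each requested pair that lies in two different clusters, and one unit for each element it moves. Without resource augmentation, the best published competitive ratios are $O(k^2\ell^2)$ and $2^{O(k)}\ell$, and for $k\ge3$ every deterministic algorithm has ratio $\Omega(k\ell)$.

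We show that randomization reduces the dependence on the number of clusters exponentially. We give an $O(k^5\log^3 n)$-competitive algorithm for arbitrary request sequences. A second algorithm is $O(\log\ell)$-competitive for every fixed $k$, which is optimal for $k\ge3$. We also prove that polynomial dependence on $k$ is necessary: for $\ell\ge k^3$, every randomized algorithm has ratio $\Omega(k/\log^6k)$. In this range the randomized competitive ratio is therefore $(k\log\ell)^{\Theta(1)}$.
\end{abstract}

\section{Introduction}

Balanced graph partitioning asks for a split of $n$ vertices into $\ell$ parts of equal size that cuts few edges. Its case $\ell=2$ is the bisection problem. Avin et al.~\cite{AvLoPS16,AvBLPS20} introduced an online version in which the edges are communication requests that arrive one by one. A request between two clusters has unit cost. The algorithm may rearrange the clusters after each request, at unit cost per moved element, but every cluster must always hold exactly $k=n/\ell$ elements. Its total cost is compared with that of an optimal offline solution \OPT, which may rearrange its clusters as well.

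The model describes virtual machines placed on servers. In this application the number of servers $\ell$ exceeds the server capacity $k$ by orders of magnitude~\cite{BBKRSV21}. A central question is therefore how the competitive ratio grows with $\ell$.

\subsection{Previous results}

The algorithm of Avin et al.~\cite{AvLoPS16} is deterministic and $O(k^2\ell^2)$-competitive. It keeps each connected component of the request graph within one cluster, and discards all components when this becomes impossible. Bienkowski et al.~\cite{BBKRSV21} showed that a variant of it is $2^{O(k)}\ell$-competitive. For $k=2$ the ratio is constant~\cite{AvBLPS20,PaPaSc21}, but for $k\ge3$ Pacut et al.~\cite{PaPaSc21} proved a deterministic lower bound of $\Omega(k\ell)$.

Much less is known about randomized algorithms. For two clusters, Bienkowski and Schmid~\cite{BieSch} obtained the ratio $\tilde O(n^{7/4})$, and they left the case of many clusters as an open problem. To our knowledge, no published algorithm has ratio $o(\ell)$, even for $k=3$. The best published randomized lower bound is $\Omega(\log k+\log\ell)$~\cite{HeNeRS21}. The gap has thus been exponential in both parameters.

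\subsection{Our contribution}

We show that the randomized ratio is logarithmic in $\ell$, up to polynomial factors, and polynomial in $k$. None of our results uses augmentation or restricts the requests.
\begin{itemize}
\item Our algorithm \GRID is $O(k^5\log^3n)$-competitive (Theorem~\ref{thm:grid}).
\item Our algorithm \RAISE has ratio $O(k^5\log\ell)+2^{O(k)}$ (Theorem~\ref{thm:raise}).
\item Every randomized algorithm has ratio $\Omega(k/\log^6k)$ if $\ell\ge k^3$ (Theorem~\ref{thm:lower}).
\end{itemize}
The paging lower bound $\Omega(\log\ell)$ holds for all $k\ge3$ (Lemma~\ref{lem:paging}). Hence, for every fixed $k\ge3$, the randomized ratio is $\Theta(\log\ell)$, whereas the deterministic one is $\Theta(\ell)$. For $k\ge3$ and $\ell\ge k^3$, the randomized ratio is $(k\log\ell)^{\Theta(1)}$. We do not determine the exponent of $k$, and we do not improve the bound of~\cite{BieSch} for $\ell=2$.

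\subsection{Our algorithmic ideas}

A component-based algorithm discards its knowledge after an epoch in which \OPT may have paid only $1$. We instead keep the components of \emph{all suffixes} of the request sequence. Those of size at most $k$ form a binary forest that depends on the input only. The algorithm selects some nodes of this forest and splits each of them into its two children. If \OPT pays little, then some slowly changing selection yields pieces that fit into the clusters.

A node has a \emph{type}, the pair of sizes of its children, and there are fewer than $k^2$ types. We describe the packing of the pieces by a binary forest too, and count its nodes by type. Exact balance then becomes a system of $k$ linear equations in these counts. Moreover, any change of the counts can be carried out by moving $O(k)$ elements per unit of change. The problem thus separates into two parts.

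The first part is to decide \emph{which} nodes of a given type to split, once their number is known. This is paging, and it costs a factor of $O(\log n)$.

The second part is to decide \emph{how many} nodes of each type to split. \RAISE increases all counts whenever the pieces do not fit. It then repairs the packing, which may take $2^{O(k)}$ moves. \GRID avoids the exponential term by choosing the counts and the packing together. This is a metrical task system on a grid of dimension $O(k^2)$.

The lower bound hides a codeword of a locally decodable code in the arrangement of large groups of elements. \OPT arranges the codeword once and then passes each parity check cheaply. An online algorithm learns the message bit by bit, and every new bit forces it to move many large groups.

\subsection{Related work}

Most earlier progress concerns relaxed models. With clusters enlarged by a factor of $1+\varepsilon$, there is a deterministic $O(k\ell\log k)$-competitive algorithm~\cite{RajWas22}. In the learning variant, all requests agree with one fixed partition; with augmentation its randomized ratio is $\Theta(\log k+\log\ell)$~\cite{HeNeRS21}. A more general learning model is studied in~\cite{RaScZa25}. Polylogarithmic ratios are also known when augmentation is allowed and all requests lie on a fixed ring~\cite{RaScZa23,BaBiET26}.

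We use several known ideas. Counting components by size is central to~\cite{HeNeRS21,BBKRSV21,BieSch}, and the repair step of \RAISE adapts the integer programming argument of~\cite{BBKRSV21}. Basiak et al.~\cite{BaBiET26} solve their ring problem through a task system with few states. The separation of ``how many'' from ``which'', with hit costs derived from offline optima, comes from work on the $k$-server problem~\cite{CoMePo08,BaBuMN15}. Our hit costs use Belady's rule~\cite{Belady66} and its stack property~\cite{MaGeST70}. Raising all variables of a violated constraint is a standard covering technique~\cite{KouYou13}. Paging with varying capacity and with general feasibility constraints is studied in~\cite{Peseri13,DorNao24}. For locally decodable codes, see~\cite{KatTre00}.

\section{Preliminaries}

\subsection{Problem definition}

Let $k,\ell\ge2$ and let $V$ be a set of $n=k\ell$ elements. A \emph{partition} assigns exactly $k$ elements to each of $\ell$ clusters. The input is a partition $p_0$ and a finite sequence of requests $(u_t,v_t)$ with $u_t\ne v_t$. In step $t$, the algorithm pays $1$ if $p_{t-1}$ separates $u_t$ from $v_t$. It then chooses $p_t$ and pays for each element that changes its cluster. A randomized algorithm is \emph{$\gamma$-competitive} if $\E[\ALG]\le\gamma\cdot\OPT+\beta$ on every input fixed in advance. Throughout, $\beta$ denotes a quantity that depends only on $k$ and $\ell$ and may differ between occurrences. Asymptotic notation hides absolute constants only, and logarithms are binary.

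Our upper bounds extend to the variant in which a move costs $\alpha\ge1$. Forward each request to the unit-cost algorithm independently with probability $1/\alpha$. The partition that serves a request is independent of that request's coin, so the expected cost is $\alpha$ times the expected unit cost on the sample. Imitating \OPT on the sample has expected unit cost at most $\OPT/\alpha+1$.

\subsection{Suffix framework}

For $1\le\tau\le t+1$, let $\C(\tau,t)$ be the set of connected components of the graph on $V$ formed by the requests of steps $\tau,\dots,t$. In particular, $\C(t+1,t)$ consists of singletons. A \emph{group} of time $t$ is a member of some $\C(\tau,t)$ that has at most $k$ elements.

Decreasing $\tau$ by one merges at most two components. Hence the groups of time $t$ form a binary forest under inclusion: its leaves are the singletons, and every other group is the disjoint union of its two \emph{children}. We call the maximal groups \emph{roots} and the non-singleton groups \emph{nodes}. The roots partition $V$, and the numbers of roots and nodes sum to $n$. Every element lies in fewer than $k$ nodes.

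A node of time $t-1$ is \emph{hit} in step $t$ if one of its children contains exactly one of $u_t,v_t$. Step $t$ is \emph{bridging} if $u_t$ and $v_t$ lie in different roots of time $t-1$. We denote the number of bridging steps by $B$.

\begin{claim}\label{cla:update}
(a) A node that is not hit in step $t$ is a node of time $t$ with the same children. Every other node of time $t$ contains both $u_t$ and $v_t$.

(b) A root of time $t-1$ that contains neither $u_t$ nor $v_t$ remains a root. If step $t$ is not bridging, then no root changes.
\end{claim}

\begin{proof}
For $\tau\le t$, we obtain $\C(\tau,t)$ from $\C(\tau,t-1)$ by uniting the components of $u_t$ and $v_t$. So a group of time $t-1$ that contains both or neither of them remains a group. Conversely, a node of time $t$ either contains both, or contains neither and was a node before. This gives (a).

Let $R$ be a root that avoids $u_t$ and $v_t$. A new group is the union of an old group containing $u_t$ and an old group containing $v_t$, and $R$ is disjoint from both. Thus $R$ remains a root. If a single root contains $u_t$ and $v_t$, then it remains a group and all other roots remain roots, so it remains a root too.
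\end{proof}

We say that the hit nodes \emph{die} in step $t$, that the other nodes of time $t-1$ \emph{survive}, and that the remaining nodes of time $t$ are \emph{born} in step $t$. A newborn node is always regarded as a new object. The nodes of time $t$ are \emph{alive} at time $t$.

\subsection{Notation}

\paragraph{Types.}
A \emph{type} is a pair $(a,b)$ of integers with $1\le a\le b$ and $a+b\le k$. There are $K\le k^2/4$ types. A node has type $(a,b)$ if its children have sizes $a$ and $b$. The vector $N_t\in\mathbb Z^K$ counts the nodes of time $t$ by type, and $r_t\in\mathbb Z^k$ counts the roots by size. Let $\one_s$ be the $s$-th unit vector of $\mathbb Z^k$, and let $M$ be the $k\times K$ matrix whose column $(a,b)$ is $\one_a+\one_b-\one_{a+b}$. Norms are $\ell_1$ unless stated otherwise.

\paragraph{States.}
A \emph{selection} at time $t$ is a set of alive nodes. Its \emph{quota} is the vector that counts them by type. A \emph{state} is a pair $x=(z,y)$ of vectors in $\{0,\dots,n\}^K$. It is \emph{feasible} at time $t$ if $z\le N_t$ and
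\begin{equation}\label{eq:balance}
r_t+Mz-My=\ell\cdot\one_k .
\end{equation}
Informally, splitting nodes according to $z$ and then merging pieces according to $y$ leaves $\ell$ pieces of size $k$. For $z\le N_t$, summing the rows of~\eqref{eq:balance} gives $\norm{y}\le n-\ell$ for every solution $y\ge0$, so the upper bound on $y$ is automatic.

A quota $z$ is \emph{sufficient} at time $t$ if $(z,y)$ is feasible for some $y$. If $z$ is sufficient and $z\le z'\le N_t$, then $z'$ is sufficient, as we may add $z'-z$ to $y$. Let $y_0$ equal $\ell$ on the types $(1,1),(1,2),\dots,(1,k-1)$ and $0$ elsewhere. Since $r_t+MN_t=n\cdot\one_1$, the state $(N_t,y_0)$ is always feasible. We put $x_0=(0,y_0)$.

\paragraph{Plans.}
A \emph{plan} is a sequence $x_0,x_1,\dots$ in which $x_t=(z_t,y_t)$ is feasible at time $t$. Selections $S=(S_0,S_1,\dots)$ \emph{follow} $z$ if each $S_t$ has quota $z_t$. We write $\var(x)=\sum_t\norm{x_t-x_{t-1}}$ for any sequence of vectors, and $\var(S)=\sum_t|S_t\triangle S_{t-1}|$. If $S$ follows $z$, then $\var(z)\le\var(S)$.

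\section{Cheap repartitioning}

We first show that states and selections are all that an algorithm has to choose.

\begin{lemma}\label{lem:realize}
Suppose that a plan $(z,y)$ and selections $S$ following $z$ are given online. Then one can serve the input online at total cost $O(k)\cdot(B+\var(S)+\var(y))$.
\end{lemma}

\begin{proof}
Fix a time and a selection. A \emph{top} is a root or a child of a selected node. Every unselected top $G$ defines a \emph{block} of size $|G|$. The \emph{holes} of this block are the maximal selected nodes inside $G$, and its \emph{own elements} are the elements of $G$ outside its holes. Each element is an own element of exactly one block, the one whose top is the smallest top containing it.

For every type $(a,b)$ we also create $y(a,b)$ numbered \emph{joints}. A joint has size $a+b$, no own elements, and two holes of sizes $a$ and $b$. Blocks and joints are called \emph{containers}. The size of a container is the number of its own elements plus the total size of its holes, and each of its holes is strictly smaller than it. Finally, we regard each cluster as a hole of size $k$.

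Every selected node is either a top or a hole of exactly one block, and not both. Counted by size, we therefore have
\begin{equation}\label{eq:blocks}
\text{blocks}-\text{holes of blocks}=\text{tops}-\text{selected nodes}=r_t+Mz .
\end{equation}
Joints minus their holes give $-My$. So~\eqref{eq:balance} says that, for each size, there are as many containers as holes. A \emph{plugging} is a size-preserving bijection from containers to holes. By induction on size, a container of size $s$ then holds exactly $s$ elements, including those of the containers nested in it. Following the plugs outwards increases the size until a cluster is reached. Hence a plugging defines a partition.

At time $0$ the blocks are singletons, and we choose a plugging that defines $p_0$. In step $t$, we keep every plug whose container and hole both still exist. Here a block still exists if there is a block with the same top and the same holes. The kept plugs use equally many containers and holes of each size, so we can complete them to a plugging, which defines $p_t$.

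\emph{Moving cost.} An element changes its cluster only if it lies in a container whose plug was not kept. Such a container is new, or it used to occupy a hole of a container that has disappeared. So the moving cost is at most the total size of the containers that appear or disappear. Joints contribute at most $k\norm{y_t-y_{t-1}}$.

To account for blocks, we first unselect the nodes of $S_{t-1}\setminus S_t$ one by one, then update the forest, and then select the nodes of $S_t\setminus S_{t-1}$ one by one. Selecting a node $G$ removes the block of the smallest top containing $G$. It creates at most three blocks, at this top and at the children of $G$. Unselecting does the reverse. Blocks depend only on the roots, the selected nodes and their children. By Claim~\ref{cla:update}, the update of the forest thus affects blocks only in a bridging step, and then only those whose tops are old or new roots inside the two bridged roots. Their total size is at most $4k$. In all, blocks contribute at most $4k\,|S_t\triangle S_{t-1}|$, plus $4k$ in a bridging step.

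\emph{Serving cost.} Suppose that step $t$ is not bridging and no node of $S_{t-1}$ is hit. Then every top of time $t-1$ contains both or neither of $u_t,v_t$. These are thus own elements of one block, and the request is free. A hit node of $S_{t-1}$ does not belong to $S_t$, so the total serving cost is at most $B+\var(S)$.
\end{proof}

\section{Maintaining the selected nodes}

In this section, a quota sequence is any sequence of non-negative integer vectors $z_t\le N_t$.

\subsection{Following a quota sequence}

We use the randomized marking algorithm for paging. With a cache of size $c$, it is $O(\log c)$-competitive~\cite{FKLMSY91}.

\begin{lemma}\label{lem:follow}
There is a randomized online procedure that, given a quota sequence $z$, outputs selections $S$ following $z$. If the input and $z$ are fixed in advance, then $\E[\var(S)]\le O(\log n)\cdot\var(S')+\beta$ for all selections $S'$ following $z$.
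\end{lemma}

\begin{proof}
We treat each type separately, so let $z_t$ and $N_t$ be numbers. Consider paging with $2n$ \emph{node pages}, $n$ \emph{spare pages} and a cache of size $2n$, which initially holds the node pages. A node born in step $t$ receives a node page that is not used by any other node of time $t-1$ or $t$.

In step $t$, we request the first $z_t$ spare pages and all node pages not used by alive nodes, and then repeat this list. The list has $z_t+2n-N_t\le2n$ pages. So the marking algorithm starts a new phase at most once in this step, and only in the first pass. After the second pass, the whole list is cached.

Let $X_t$ be the set of alive nodes whose pages are outside the cache. There are $n$ pages outside the cache and at most $n-z_t$ of them are spare, so $|X_t|\ge z_t$. We choose $S_t\subseteq X_t$ of size $z_t$, retaining as many nodes of $S_{t-1}$ as possible. Then
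\[
|S_{t-1}\setminus S_t|\le|X_{t-1}\setminus X_t|+|z_t-z_{t-1}| .
\]
A node leaves $X_{t-1}$ only by dying, and its page then causes a fault. Thus $\var(S)$ is at most twice the number of faults plus $3\var(z)$.

An offline paging algorithm can keep exactly the pages of $S'_t$ and the last $n-z_t$ spare pages outside the cache during step $t$. It incurs at most $\var(S')+\var(z)\le2\var(S')$ faults, and the lemma follows.
\end{proof}

\subsection{Greedy processes}

Fix the input. We rank the nodes so that a node that dies later has higher rank, and nodes that never die rank highest. Ties are broken by a fixed order of birth. A \emph{greedy insertion} of type $e$ adds to a set $A$ the highest-ranked alive node of type $e$ outside $A$.

A \emph{greedy process} starts with $A=\emptyset$. In each step it loses the nodes that die and then makes greedy insertions. Whether it inserts, and which type, may depend only on the requests so far and on the current quota of $A$. Such a process looks into the future, but its quota does not.

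\begin{claim}\label{cla:online}
The quota of a greedy process after step $t$, and the number of nodes of each type that it loses in step $t$, depend only on the first $t$ requests.
\end{claim}

\begin{proof}
Call a node born by step $t$ \emph{late} if it is alive at time $t$, and \emph{early} otherwise. Whatever the later requests are, late nodes outrank early ones, and the order of the early ones is the same. We show that throughout the first $t$ steps, the set of early nodes in $A$ and the number of late nodes of each type in $A$ do not depend on the later requests.

This follows by induction on the operations. Only early nodes die. An insertion takes a late node exactly when $A$ holds fewer late nodes of that type than have been born so far. Otherwise it takes the highest-ranked alive early node of that type outside $A$.
\end{proof}

For sets $S$ and $A$ of alive nodes of one type, let
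\[
\gap(S,A)=\max_U\,\bigl(|S\cap U|-|A\cap U|\bigr),
\]
where $U$ ranges over the upward-closed sets of the ranking, including $\emptyset$. In particular, $\gap(S,A)\ge\max\{0,|S|-|A|\}$.

\begin{claim}\label{cla:gap}
(a) Removing the nodes that die in a step from both sets does not increase the gap.

(b) Adding a node to $S$ or removing a node from $A$ increases the gap by at most $1$. The opposite operations do not increase it.

(c) If the gap is positive, then a greedy insertion into $A$ is possible and decreases the gap by $1$.
\end{claim}

\begin{proof}
The dying nodes rank below all survivors. Removing them amounts to restricting the maximum to fewer sets $U$, which gives (a). Part (b) is immediate. For (c), any $U$ with a positive difference contains a node of $S\setminus A$. It therefore contains the highest-ranked alive node of this type outside $A$.
\end{proof}

\subsection{Hit costs}

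For a type $e$ and an integer $j\ge0$, consider the greedy process that in step $t$ inserts nodes of type $e$ until it holds $\min\{j,N_t(e)\}$ of them. Let $A^{e,j}_t$ be its set after step $t$, and let $h^e_t(j)$ be the number of nodes it loses in step $t$. We define
\[
h_t(z)=\sum_e h^e_t(z(e))\qquad\text{and}\qquad \hit(z)=\sum_t h_t(z_t),
\]
for a vector and a quota sequence, respectively. By Claim~\ref{cla:online}, the function $h_t$ is known in step $t$. The next lemma says that these memoryless costs measure how hard it is to follow $z$.

\begin{lemma}\label{lem:hit}
Fix a quota sequence $z$.

(a) Some selections $S'$ following $z$ satisfy $\var(S')\le2\hit(z)+5\var(z)$.

(b) All selections $S$ following $z$ satisfy $\hit(z)+\var(z)\le4\var(S)$.
\end{lemma}

\begin{proof}
We fix one type and omit it from the notation. We first show by induction that $A^j_t\subseteq A^{j+1}_t$. This is clear if $N_t\le j+1$. Otherwise, let $R\subseteq R'$ be the survivors of $A^j_{t-1}$ and $A^{j+1}_{t-1}$, so that $|R'\setminus R|\le1$. The first process adds the $i=j-|R|$ best nodes outside $R$. Each of them lies in $R'$ or is among the $i$ best nodes outside $R'$, and the second process adds at least $i$ nodes. This proves the inclusion. The two sets differ in at most one node, and hence
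\begin{equation}\label{eq:lip}
|h_t(j)-h_t(j')|\le|j-j'| .
\end{equation}

For (a), take $S'_t=A^{z_t}_t$ and put $\delta_t=|z_t-z_{t-1}|$. In step $t$, at most $h_t(z_{t-1})+\delta_t\le h_t(z_t)+2\delta_t$ nodes leave this selection. The number of nodes that enter it is larger by at most $\delta_t$.

For (b), we track $\gap(S_t,A^{z_t}_t)$, which starts at $0$ and is never negative. Let $j=z_{t-1}$. Both $S_{t-1}$ and $A^j_{t-1}$ have $j$ nodes. Suppose that $g$ nodes of the former and $h=h_t(j)$ nodes of the latter die in step $t$. Removing them does not increase the gap, and leaves it at least $h-g$. By Claim~\ref{cla:gap}, refilling the second set to $A^j_t$ decreases the gap by at least $h-g$. Passing to $S_t$ and $A^{z_t}_t$ then increases it by at most $|S_t\setminus S_{t-1}|+\delta_t$. As $g\le|S_{t-1}\setminus S_t|$, summing over all steps gives
\[
\sum_t h_t(z_{t-1})\le\var(S)+\var(z).
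\]
By~\eqref{eq:lip}, $\hit(z)\le\var(S)+2\var(z)$. It remains to use $\var(z)\le\var(S)$.
\end{proof}

\section{Two logarithmic algorithms}

In step $t$, each of our algorithms serves the request, updates the groups, and chooses a feasible state $x_t=(z_t,y_t)$. It then obtains $S_t$ from Lemma~\ref{lem:follow}, using independent random bits, and $p_t$ from Lemma~\ref{lem:realize}. The two algorithms differ only in the choice of $x_t$.

\subsection{Definition of Raise}

Consider the following greedy process. In step $t$, while the quota of $A$ is not sufficient, it performs a \emph{round}: one greedy insertion for every type that has an alive node outside $A$. The loop ends because $N_t$ is sufficient.

\RAISE lets $z_t$ be the resulting quota, which it can compute by Claim~\ref{cla:online}. It lets $y_t$ be a vector closest to $y_{t-1}$ for which $(z_t,y_t)$ is feasible.

\subsection{Definition of Grid}

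In a metrical task system~\cite{BoLiSa92}, an algorithm occupies a point of a finite metric space. In step $t$ it sees a non-negative cost function $c_t$, moves to a point $x$, and pays the distance moved plus $c_t(x)$. The following claim is derived in Appendix~\ref{sec:grid} from a result of Bubeck et al.~\cite{BuCoLL21}.

\begin{claim}\label{cla:grid}
Metrical task systems on $\{0,\dots,n\}^d$ with the $\ell_1$ metric admit a randomized $O(d\log^2(dn))$-competitive algorithm.
\end{claim}

\GRID runs this algorithm on the set of all states, so $d=2K$. It starts at $x_0$ and uses the cost functions
\begin{equation}\label{eq:task}
c_t(x)=\min\bigl\{\,h_t(z')+2\norm{x-x'} \;:\; x'=(z',y')\text{ is feasible at time }t\,\bigr\}.
\end{equation}
If that algorithm moves to $\bar x_t$, then \GRID lets $x_t$ be a minimizer in the definition of $c_t(\bar x_t)$.

\section{Analysis roadmap}

We compare both algorithms with one offline plan, constructed in Section~\ref{sec:offline}.

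\begin{lemma}\label{lem:offline}
For every input, there are a plan $x^*=(z^*,y^*)$ and selections $S^*$ following $z^*$ such that $\var(S^*)+\var(y^*)\le O(k^2)\cdot\OPT+\beta$. Moreover, $B\le O(k)\cdot\OPT+\beta$.
\end{lemma}

The next two lemmas are proved in Section~\ref{sec:plans}.

\begin{lemma}\label{lem:gridplan}
The plan $x=(z,y)$ of \GRID satisfies
\[
\E[\hit(z)+\var(x)]\le O(k^2\log^2n)\cdot(\var(S^*)+\var(y^*))+\beta .
\]
\end{lemma}

\begin{lemma}\label{lem:raiseplan}
Let $(z,y)$ be the plan of \RAISE. Some selections $S'$ following $z$ satisfy $\var(S')\le2K\cdot\var(S^*)$. Moreover, $\var(y)\le2^{O(k)}\cdot(\var(S^*)+B)$.
\end{lemma}

\begin{theorem}\label{thm:grid}
\GRID is $O(k^5\log^3n)$-competitive.
\end{theorem}

\begin{proof}
The plan is independent of the random bits used in Lemma~\ref{lem:follow}. We condition on the plan and apply that lemma to the selections of Lemma~\ref{lem:hit}(a). Together with Lemma~\ref{lem:realize}, this bounds the expected cost by
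\[
O(k)\cdot B+O(k\log n)\cdot\E[\hit(z)+\var(x)]+\beta .
\]
By Lemmas~\ref{lem:gridplan} and~\ref{lem:offline}, this is $O(k\log n\cdot k^2\log^2n\cdot k^2)\cdot\OPT+\beta$.
\end{proof}

\begin{theorem}\label{thm:raise}
\RAISE is $\bigl(O(k^5\log\ell)+2^{O(k)}\bigr)$-competitive.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:realize}, \ref{lem:follow} and~\ref{lem:raiseplan}, the expected cost is at most
\[
O(k^3\log n)\cdot\var(S^*)+2^{O(k)}\cdot(\var(S^*)+B)+\beta .
\]
Now apply Lemma~\ref{lem:offline} and $\log n=\log k+\log\ell$.
\end{proof}

\section{Analysis: the offline plan}\label{sec:offline}

We prove Lemma~\ref{lem:offline}. The idea is to forget what is known about a cluster of \OPT whenever its content changes, and to relearn it from the subsequent requests.

\subsection{Defining the plan}

Let $Q_t$ be the partition with which \OPT serves request $t$, modified as follows: if it separates $u_t$ from $v_t$, we swap $u_t$ with an element other than $v_t$ from the cluster of $v_t$. Let $Q_0=p_0$. Then $Q_t$ keeps $u_t$ and $v_t$ together, and the sequence $Q$ makes at most $4\cdot\OPT$ moves. Let $m_t$ be the number of clusters whose contents differ in $Q_{t-1}$ and $Q_t$. Each of them loses an element, so $\sum_tm_t\le4\cdot\OPT$.

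We maintain a family $\F_t$ of disjoint \emph{fragments} that cover $V$, starting with singletons. In step $t$, we first \emph{dissolve} all fragments of the $m_t$ changed clusters into singletons, and call the result $\F'_t$. If $u_t$ and $v_t$ lie in different members of $\F'_t$, we unite these two members and call the step \emph{merging}. The result is $\F_t$.

Fix a cluster, and let $\tau\le t$ be the last step in which it changed, or $\tau=1$ if there is none. Every request of steps $\tau,\dots,t$ has both or none of its endpoints in this cluster. Its fragments are therefore exactly the members of $\C(\tau,t)$ that it contains. In particular, every member of $\F_t$ is a group of time $t$, and every member of $\F'_t$ is a group of time $t-1$.

Let $S^*_t$ consist of all nodes that are not contained in a fragment, and let $z^*_t$ be its quota. The blocks of this selection are the fragments, and they have no holes. By~\eqref{eq:blocks}, the vector $r_t+Mz^*_t$ counts the fragments by size. In every cluster of $Q_t$, merge the fragments one at a time, in an order that depends only on the set of its fragments. Let $y^*_t$ count these merges by type. They leave $\ell$ sets of size $k$, so $(z^*_t,y^*_t)$ is feasible. At time $0$ this state is $x_0$.

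\subsection{Bounding its variation}

Let $m=\sum_t m_t$, and let $f$ be the number of merging steps. Dissolving a cluster creates fewer than $k$ additional fragments, and a merging step removes one. Hence $f\le n+km$. Every bridging step is merging, which gives the bound on $B$.

A cluster contributes fewer than $k$ merges to $y^*_t$, and its contribution changes only when it is dissolved or contains the request of a merging step. Thus $\var(y^*)\le2k(m+f)$.

Dissolving a cluster adds fewer than $k$ nodes to the selection. It remains to consider the effect of the request itself.
\begin{itemize}
\item Suppose that the step is merging. A node that avoids $u_t$ and $v_t$ survives. If it lies in the united fragment, then it lay in one of its two parts, as all three sets were groups of time $t-1$. So its membership in the selection does not change. Fewer than $2k$ old nodes and fewer than $k$ new nodes contain $u_t$ or $v_t$. Hence the selection changes by at most $3k$ nodes.
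\item Suppose that $u_t$ and $v_t$ lie in one member $F$ of $\F'_t$. Every hit node lies inside $F$, since it is the parent of a proper subgroup of $F$. The roots do not change, so neither does the total number of nodes. As $F$ contains $|F|-1$ nodes at both times, all newborn nodes lie inside $F$ too. Hence the selection does not change.
\end{itemize}
Altogether, $\var(S^*)+\var(y^*)\le3km+5kf\le O(k^2)\cdot\OPT+5kn$. This proves Lemma~\ref{lem:offline}.

\section{Analysis: the online plans}\label{sec:plans}

\begin{proof}[Proof of Lemma~\ref{lem:gridplan}]
By the triangle inequality and~\eqref{eq:task},
\[
\hit(z)+\var(x)\le\var(\bar x)+\sum_t\bigl(h_t(z_t)+2\norm{x_t-\bar x_t}\bigr)=\var(\bar x)+\sum_tc_t(\bar x_t).
\]
The right-hand side is the cost of the task system algorithm. The plan $x^*$ is an offline solution of the same task system, and $c_t(x^*_t)\le h_t(z^*_t)$. By Lemma~\ref{lem:hit}(b), its cost is at most
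\[
\hit(z^*)+\var(z^*)+\var(y^*)\le4\var(S^*)+\var(y^*).
\]
The lemma follows from Claim~\ref{cla:grid} with $d=2K$.
\end{proof}

For \RAISE we need the sensitivity theorem of Cook et al.~\cite{CoGeST86}; see also~\cite[Corollary~17.2a]{Schrij86}. Let $W$ be an integer matrix with $K$ columns whose subdeterminants have absolute value at most $\Delta$. Suppose that $Wy\le b$ and $Wy\le b'$ both have integer solutions. Then every integer solution of the first system is within $\ell_\infty$-distance $K\Delta(\norm{b-b'}_\infty+2)$ of an integer solution of the second.

\begin{proof}[Proof of Lemma~\ref{lem:raiseplan}]
Let $S'_t$ be the set $A$ of the greedy process after step $t$. Our potential is the sum, over all types, of the gap between the nodes of that type in the offline selection and in $A$. In step $t$, we first remove the dying nodes, then change the offline selection to $S^*_t$, and then perform the rounds. By Claim~\ref{cla:gap}, the first two operations raise the potential by at most $|S^*_t\setminus S^*_{t-1}|$.

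Before a round, the quota of $A$ is not sufficient, whereas $z^*_t$ is. So $S^*_t$ has more nodes of some type than $A$. The gap of this type is positive, and the round decreases the potential by at least $1$. Hence there are at most $\var(S^*)$ rounds. Each inserts at most $K$ nodes, and each inserted node leaves $A$ at most once. Thus $\var(z)\le\var(S')\le2K\cdot\var(S^*)$.

The vector $y_t$ is an integer solution of $My=b_t$, $y\ge0$, where $b_t=r_t+Mz_t-\ell\cdot\one_k$. If $b_t=b_{t-1}$, then $y_t=y_{t-1}$. Otherwise we apply the sensitivity theorem. The matrix $M$ has $k$ rows, and its columns have Euclidean length at most $\sqrt5$. By Hadamard's inequality, we may take $\Delta=5^{k/2}$ for the matrix formed by $M$, $-M$ and $-I$. Therefore
\[
\norm{y_t-y_{t-1}}\le3K^2\cdot5^{k/2}\cdot\norm{b_t-b_{t-1}}_\infty .
\]
By Claim~\ref{cla:update}(b), $\sum_t\norm{b_t-b_{t-1}}_\infty\le2\var(z)+2kB$, and the lemma follows.
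\end{proof}

\section{Lower bounds}

By Yao's principle, it suffices to analyze deterministic algorithms on arbitrarily long random inputs. An \emph{item} is a set of elements, and \emph{requesting an item} means requesting the edges of a spanning tree on it.

\subsection{Dependence on the number of clusters}

The first bound is the usual paging argument~\cite{FKLMSY91}; compare~\cite{HeNeRS21}. We include it to cover every $k\ge3$.

\begin{lemma}\label{lem:paging}
For $k\ge3$, every randomized algorithm has ratio $\Omega(\log\ell)$.
\end{lemma}

\begin{proof}
Divide $V$ into three special items of sizes $k-1$, $k-1$ and $2$, and $m=\ell-2$ \emph{pages} of size $k$. In each round, request the special items and one uniformly random page. No two special items fit into one cluster, so every partition splits a special item or a page. An online algorithm thus pays at least $1/m$ per round in expectation.

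An offline algorithm keeps only one page split. Two elements of this page complete the items of size $k-1$, and the item of size $2$ takes their place. Changing the split page costs at most $6$. By always splitting the page that will be requested last, the algorithm pays this once per $\Omega(m\log m)$ rounds on average.
\end{proof}

\subsection{Dependence on the cluster size}

Let $k$ be sufficiently large and $\ell\ge k^3$. Let $\mathbb F$ be the field of characteristic $2$ with $\log^2k\le|\mathbb F|<2\log^2k$. Fix $H\subseteq\mathbb F$ of size $\lceil\log k\rceil$, and put
\[
q=|\mathbb F|-1,\qquad d=\lceil\log k/\log\log k\rceil,\qquad D=|\mathbb F|^d,\qquad m=(D-1)/q .
\]
Then $q$ is odd, $|H|^d\ge k$ and $d(|H|-1)\le q-1$. Also $D=k^{2+o(1)}$, so $2D+2\le\ell$. For a point $\xi\in\mathbb F^d$, the lines through $\xi$, with $\xi$ removed, are $m$ disjoint sets of $q$ points. We call them the \emph{checks} of $\xi$. The next claim is the standard local decoding of Reed--Muller codes.

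\begin{claim}\label{cla:code}
For every $\sigma:H^d\to\{0,1\}$ there is $w:\mathbb F^d\to\{0,1\}$ such that $\sum_{\eta\in L}w(\eta)\equiv\sigma(\xi)\pmod2$ for every $\xi\in H^d$ and every check $L$ of $\xi$.
\end{claim}

\begin{proof}
Interpolate $\sigma$ by a polynomial $f$ of degree less than $|H|$ in each variable. Its total degree is at most $|\mathbb F|-2$. As $\sum_{s\in\mathbb F}s^i=0$ for $0\le i\le|\mathbb F|-2$, the values of $f$ on any line sum to zero. Let $w=\pi\circ f$, where $\pi:\mathbb F\to\mathbb F_2$ is $\mathbb F_2$-linear and $\pi(1)=1$.
\end{proof}

\paragraph{Tests.}
Put $\mu=2q+1$, $\Lambda=q(\mu+2)$, $C=\lceil3k/5\rceil$ and $P=k-C-\Lambda$. A \emph{test} is given by a check $L$ and a number $\omega\in\{q,q+1\}$. It divides $V$ into the following items.
\begin{itemize}
\item There are $2D$ \emph{anchors}, $D$ of which are indexed by $\mathbb F^d$. Each anchor has a fixed \emph{core} of $C$ elements. The $q$ anchors indexed by $L$ are \emph{bare}: they consist of the core only. Every other anchor also includes one of $2D-q$ fixed \emph{tails} of $\Lambda-\mu$ elements.
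\item For each \emph{kind} $i\in\{0,1\}$, there are $D$ \emph{partners} of size $P-i$, $D$ \emph{fillers} of size $\mu+i$, and $q$ \emph{tokens} of size $\Lambda+i$.
\item There are $(q+1)/2$ \emph{pebbles} of size $2$.
\item There is a \emph{checker} of size $k-q\mu-\omega$ and a \emph{dump} of size $k-q\Lambda-2q-1+\omega$.
\item The remaining elements form $\ell-2D-2$ items of size $k$.
\end{itemize}
The items are the same in all tests, with two exceptions. Between consecutive tests, the anchors that become bare pass their tails to those that cease to be bare. Also, one element belongs to the checker or to the dump, depending on $\omega$. A partition \emph{passes} a test if it splits no item.

\begin{claim}\label{cla:test}
(a) In a partition that passes the test $(L,\omega)$, every anchor shares its cluster with exactly one partner. The number $c$ of bare anchors with a partner of kind $1$ satisfies $c\equiv\omega\pmod2$.

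(b) Every matching of anchors to partners with $c\equiv\omega\pmod2$ extends to a passing partition. If the same matching suits two consecutive tests, then the extension for the first can be turned into one for the second by $O(q^3)$ moves.
\end{claim}

\begin{proof}
The items of size $k$ fill their own clusters. The anchors, the checker and the dump are larger than $k/2$, so each remaining cluster holds exactly one of them. A partner does not fit beside the checker or the dump, and two partners do not fit beside an anchor. Hence every anchor has exactly one partner. With a partner of kind $i$, the room left in its cluster is $\Lambda+i$ if the anchor is bare, and $\mu+i$ otherwise.

A room of size $\mu+i$ cannot hold a token, and all pebbles together have size $q+1<\mu$. So it holds a filler. No item has size $1$, so this filler has kind $i$ and fills the room. This leaves $q$ fillers, exactly $c$ of them of kind $1$.

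The room beside the checker has size $q\mu+\omega<\Lambda$, so it holds no token. With fewer than $q$ fillers, it would hold at most $(q-1)(\mu+1)+q+1<q\mu$ elements. It therefore holds all $q$ remaining fillers, and pebbles fill the other $\omega-c$ places. This proves (a).

For (b), give each anchor a token, if it is bare, or a filler, if it is not, of the same kind as its partner. Put the remaining fillers and $(\omega-c)/2$ pebbles with the checker. The remaining tokens and pebbles have total size $(q\Lambda+q-c)+(q+1-\omega+c)$, which is exactly the room beside the dump. Between two tests, only $O(q)$ tails, fillers, tokens and pebbles move, together with at most one further element. Each of them has size $O(q^2)$.
\end{proof}

\begin{theorem}\label{thm:lower}
For $\ell\ge k^3$, every randomized algorithm has ratio $\Omega(k/\log^6k)$.
\end{theorem}

\begin{proof}
To \emph{issue} a test, we request all its items and repeat this list $2n$ times. The input starts with one arbitrary test and continues in phases. In each phase we draw $\sigma:H^d\to\{0,1\}$ uniformly at random, and run one \emph{round} for every $\xi\in H^d$, in a fixed order. This round issues the tests $(L,\omega)$ for all $m$ checks $L$ of $\xi$, where $\omega\equiv\sigma(\xi)\pmod2$.

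At the start of a phase, the offline algorithm takes $w$ from Claim~\ref{cla:code} and gives anchor $\eta$ a partner of kind $w(\eta)$. The unindexed anchors take the other partners. This matching suits all tests of the phase. By Claim~\ref{cla:test}(b), the phase costs at most
\[
(2D+2)\cdot k+|H|^d\cdot m\cdot O(q^3)=O(|H|^d\cdot m\cdot q^3),
\]
where we used $D\le2qm$ and $k\le|H|^d$.

Now fix a deterministic online algorithm. If it never holds a passing partition during a test, then it pays at least $1$ in each of the $2n$ repetitions. In this case we add, at the end of the test, a detour to a passing partition and back. The detours at most double its cost. So we may assume that in every test there is a moment at which it holds a passing partition. We call the first such moment the \emph{checkpoint} of the test.

Consider the round of $\xi$, and let $p$ be the partition at the last checkpoint before this round. It is independent of $\sigma(\xi)$. Call a check $L$ of $\xi$ \emph{wrong} if the number of anchors of $L$ that have a partner of kind $1$ in $p$ differs in parity from $\sigma(\xi)$. The expected number of wrong checks is $m/2$.

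By Claim~\ref{cla:test}(a), at the checkpoint of a wrong check $L$, some anchor of $L$ has a different partner than in $p$. Its core and its former partner are then in different clusters, so all elements of one of them have moved. These are at least $k/4$ elements. The checks are disjoint, so different checks account for different elements. The expected cost between the last checkpoint before the round and the last checkpoint of the round is thus at least $km/8$.

These intervals are disjoint for different rounds. Hence the original algorithm pays $\Omega(|H|^d\cdot m\cdot k)$ per phase in expectation, and its ratio is $\Omega(k/q^3)=\Omega(k/\log^6k)$.
\end{proof}

\section{Final remarks}

Exact capacities do not force a linear dependence on the number of clusters, but they do force a polynomial dependence on their size. The exponent of $k$ lies between $1$ and $5$, and we leave it open. Our upper bound loses $k^2$ in the offline plan, $k^2$ in the dimension of the grid, and $k$ in realizing a change of state. We also do not know whether a ratio of $k^{O(1)}\log\ell$ holds for all $k$ and $\ell$.

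For fixed $k$, \RAISE can execute step $t$ in time polynomial in $n$ and $t$, since there are only $(n+1)^{2K}$ states. We make no claim of efficiency when $k$ grows, as deciding whether a quota is sufficient is a bin packing problem.

\appendix

\section{Proof of Claim~\ref{cla:grid}}\label{sec:grid}

Bubeck et al.~\cite{BuCoLL21} give a randomized $O(\log s)$-competitive algorithm for metrical task systems on hierarchically separated trees with $s$ points, and hence on all $s$-point ultrametrics. We apply it to an ultrametric built from a hierarchy of nets.

\begin{proof}[Proof of Claim~\ref{cla:grid}]
Let $X=\{0,\dots,n\}^d$ and $J=\lceil\log(dn)\rceil$. For $0\le j\le J$, let $X_j$ be a maximal subset of $X$ whose points are at distance at least $2^j$ from each other. Then $X_0=X$, and every point is at distance less than $2^j$ from $X_j$.

A \emph{stack} is a tuple $(a_0,\dots,a_J)$ with $a_j\in X_j$ and $\norm{a_j-a_{j-1}}\le3\cdot2^j$ for $j\ge1$. Comparing volumes shows that a ball of radius $R$ contains at most $(1+2R/\rho)^d$ points at mutual distance at least $\rho$. So there are at most $3^d$ choices of $a_J$, and at most $13^d$ choices of $a_{j-1}$ given $a_j$. The number of stacks is therefore $2^{O(dJ)}$.

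Let the distance between two distinct stacks be $2^j$, where $j$ is the largest index at which they differ. This is an ultrametric. The points $a_0$ of two such stacks are at distance at most $24\cdot2^j$. Indeed, for $j<J$ both are within $\sum_{i\le j+1}3\cdot2^i\le12\cdot2^j$ of the common point $a_{j+1}$, and for $j=J$ the diameter of $X$ is at most $2^J$.

We give each stack the task cost of its point $a_0$, run the algorithm of~\cite{BuCoLL21} on the stacks, and occupy the point $a_0$ of its current stack. Our expected cost is at most $O(dJ)$ times the optimal cost on stacks, plus an additive constant.

It remains to lift an offline solution $x_0,x_1,\dots$ to stacks. We keep $a_0=x_t$. For $j\ge1$, we set $a_j$ to a point of $X_j$ nearest to $x_t$ at the start, and again whenever $\norm{a_j-x_t}\ge2^{j+1}$. Then $\norm{a_j-a_{j-1}}\le2^{j+1}+2^j$, so we always have a stack. Between two settings of $a_j$, the solution travels at least $2^j$. Each of the $J+1$ indices thus contributes at most $\var(x)$ to the movement cost, and the task costs are unchanged. The resulting ratio is $O(dJ^2)$.
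\end{proof}

\end{document}
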